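\documentclass[11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\AdS}{\mathrm{AdS}^{n+1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\title[The asymptotic Plateau problem in anti-de Sitter space]{Spacelike hypersurfaces of constant higher order mean curvature in anti-de Sitter space with prescribed boundary at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

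\begin{document}

\begin{abstract}
We solve the asymptotic Plateau problem for spacelike hypersurfaces of constant $k$-th mean curvature in anti-de Sitter space, in every dimension, for every $k$ and every spacelike boundary of class $C^1$. For $k\geq3$ the result fails for Lipschitz boundaries. For the scalar curvature it holds for every acausal boundary, and this produces constant scalar curvature foliations in all quasi-Fuchsian anti-de Sitter spacetimes. The curvature estimate comes from a two-point maximum principle, in which we first obtain a semi-convexity bound at the maximum point and then apply a concavity inequality that requires it.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $2\leq k\leq n$, and let $\bS^n_+=\{x=(x_1,\dots,x_n,\rho)\in\bS^n:\rho>0\}$ be the open hemisphere, with its round metric $g_{\bS}$, connection $D$ and distance $\dist$. The simply connected anti-de Sitter space is
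\[
\AdS=\bS^n_+\times\bR,\qquad ds^2=\rho^{-2}(g_{\bS}-dt^2),
\]
and its boundary at infinity is $\bS^{n-1}\times\bR$. An \emph{entire spacelike hypersurface} $\Sigma$ is the graph of a smooth function $u$ on $\bS^n_+$ with $|Du|<1$. Such a function extends continuously to the equator, and we denote the graph of its boundary values by $\partial_\infty\Sigma$.

Let $\Lambda$ be the graph of a function $\varphi:\bS^{n-1}\to\bR$. We call $\Lambda$ \emph{acausal} if
\[
|\varphi(\theta)-\varphi(\theta')|<\dist(\theta,\theta')\quad\text{whenever }\theta\neq\theta',
\]
and \emph{spacelike of class $C^1$} if $\varphi\in C^1$ and $|D\varphi|<1$. Given an acausal $\Lambda$ and a constant $\sigma>0$, the asymptotic Plateau problem asks for an entire spacelike hypersurface whose principal curvatures satisfy
\begin{equation}\label{eq}
H_k^{1/k}(\kappa)=\sigma,\qquad \kappa\in\Gamma_k,
\end{equation}
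and for which
\begin{equation}\label{bc}
\partial_\infty\Sigma=\Lambda .
\end{equation}
Here $H_k=\binom nk^{-1}\sigma_k$ is the normalized elementary symmetric polynomial and $\Gamma_k=\{H_1>0,\dots,H_k>0\}$ is the G\r{a}rding cone. The case $k=n$ is that of the Gauss--Kronecker curvature. The case $k=2$ is intrinsic, since the scalar curvature of $\Sigma$ equals $-n(n-1)(1+H_2)$.

For the mean curvature the corresponding problem is completely understood, through the work of Bonsante--Schlenker \cite{BSch}, Andersson--Barbot--B\'eguin--Zeghib \cite{ABBZ}, Tamburelli \cite{Tam} and Trebeschi \cite{Tre}. In the fully nonlinear range, the case $n=k=2$ was solved by Barbot, B\'eguin and Zeghib \cite{BBZ} in the presence of a cocompact group, and by Bonsante and Seppi \cite{BSe} in general. The extension of \cite{BBZ} to higher dimensions is raised in the problem list \cite{Questions}, in the section on geometric time functions, where the scalar curvature is mentioned explicitly.

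Much less is known when $n\geq3$. Gerhardt \cite{Ger} constructed closed hypersurfaces of prescribed scalar curvature in Lorentzian manifolds, assuming barriers and a strictly convex function between them. In Minkowski space, entire hypersurfaces of constant scalar curvature with general asymptotic data were obtained by Bayard and Seppi \cite{BaS}, using estimates of Bayard \cite{Bay06} and Urbas \cite{Urb}. With the anti-de Sitter version of that theorem as a stated goal, Bayard \cite{Bay26} recently solved the Dirichlet problem for $k=2$ on bounded domains with strictly convex data. He identifies the missing maximum principle for second derivatives as the main obstacle when $2<k<n$. As far as we know, the problem \eqref{eq}--\eqref{bc} has remained open for $n\geq3$, even for smooth $\Lambda$.

Our first result treats all $k$.

\begin{theorem}\label{thmA}
Let $2\leq k\leq n$ and $\sigma>0$, and let $\Lambda$ be spacelike of class $C^1$. Then there is a unique entire spacelike hypersurface $\Sigma_\sigma$ satisfying \eqref{eq}--\eqref{bc}. It is complete, and its principal curvatures tend to $\sigma$ at infinity.
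\end{theorem}

For the scalar curvature, no regularity of the boundary is needed.

\begin{theorem}\label{thmB}
Let $k=2\leq n$ and $\sigma>0$, and let $\Lambda$ be acausal. Then there is a unique entire spacelike hypersurface $\Sigma_\sigma$ satisfying \eqref{eq}--\eqref{bc}. Consequently, for every constant less than $-n(n-1)$, exactly two entire spacelike hypersurfaces with boundary $\Lambda$ have this constant as their scalar curvature.
\end{theorem}

The difference between the two statements cannot be removed.

\begin{theorem}\label{thmC}
Let $3\leq k\leq n$. There is $c=c(n,k)>0$ such that, for each $m\in(0,1)$, the graph of some $m$-Lipschitz function $\varphi$ bounds no entire spacelike hypersurface satisfying \eqref{eq} with $0<\sigma<cm$.
\end{theorem}

To describe the dependence on $\sigma$, recall that the domain of dependence of an entire spacelike hypersurface with boundary $\Lambda$ is (see \cite{BSch,Tre})
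\[
\Omega(\Lambda)=\{(x,t)\in\AdS:\ |t-\varphi(\theta)|<\dist(x,\theta)\ \text{ for all }\theta\in\bS^{n-1}\}.
\]
The \emph{past of the convex hull}, $\Omega^-(\Lambda)$, consists of the points of $\Omega(\Lambda)$ lying strictly below some totally geodesic spacelike hyperplane whose boundary lies weakly below $\Lambda$. A \emph{quasi-Fuchsian} spacetime \cite{BM} is a time-oriented, globally hyperbolic quotient of $\Omega(\Lambda)$ by a discrete group of isometries, with $\Lambda$ acausal and with compact Cauchy hypersurfaces. The image of $\Omega^-(\Lambda)$ is the past of its convex core.

\begin{corollary}\label{cor}
In Theorems \ref{thmA} and \ref{thmB}, the hypersurfaces $\Sigma_\sigma$, $0<\sigma<\infty$, form a continuous foliation of an open subset of $\Omega(\Lambda)$ containing $\Omega^-(\Lambda)$, and $\sigma$ decreases towards the future.

In a quasi-Fuchsian spacetime of any dimension, every constant less than $-n(n-1)$ is the scalar curvature of exactly two spacelike Cauchy hypersurfaces. Those with positive mean curvature foliate an open set containing the past of the convex core, and their scalar curvature is a time function on this set.
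\end{corollary}

\begin{remark}
This is the scalar curvature time asked for in \cite{Questions}, for quasi-Fuchsian spacetimes. We do not claim that the leaves avoid the convex core when $n\geq3$; by uniqueness, no other choice of leaves is possible. Boundaries containing lightlike segments are not considered here.
\end{remark}

The main step is a curvature estimate. Its strategy resembles one in the work of B.~Wang \cite{Wang} on the Guan--Spruck problem \cite{GS} in hyperbolic space, which was solved for all $H_k$ by Mei and Yan \cite{MY}. Wang uses the inequality at the maximum point twice. With a moderate parameter in the test function, it first yields a lower bound for the principal curvatures at that one point. This bound makes available a concavity inequality that is valid only under semi-convexity, and a second use of the same inequality then gives the estimate.

We carry out a similar reduction for a function of two points of $\Sigma$. The parameter is now the factor by which the motion of one point is stretched relative to the other. The value $0$ gives a lower bound for the curvature at the second point in the direction of the chord (Lemma \ref{lower}). A concavity inequality (Lemma \ref{concavity}) then allows us to use a large negative value.

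\begin{remark}
The two-point function is built from the chord quantity in the non-collapsing estimates of Andrews \cite{And}, Andrews--Langford--McCoy \cite{ALM} and Brendle \cite{Bre}, with a concave modulus in the manner of Ishii and Lions \cite{IL}. When $k=2$ our estimate is purely interior. In Euclidean space, such estimates were recently proved in all dimensions by Li and Wu \cite{LW} for the Hessian equation and by Qiu and Yan \cite{QY} for graphs of constant scalar curvature. Two-point and three-point maximum principles, with a localizing penalty, have been applied to the quadratic Hessian equation by Hung, Liu and Trudinger; see \cite{HLT} and the references there. None of these results is used in our proofs.
\end{remark}

Section \ref{sec:prelim} collects the geometric and algebraic tools. We prove the curvature estimate in Section \ref{sec:curv} and the gradient estimate in Section \ref{sec:grad}. Theorems \ref{thmA} and \ref{thmB} and Corollary \ref{cor} are deduced in Section \ref{sec:exist} by deforming the boundary at infinity, so that no Dirichlet problem on a bounded domain is needed. Theorem \ref{thmC} is proved in Section \ref{sec:example}.

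\section{Preliminaries}\label{sec:prelim}

\subsection{The quadric model for $\AdS$}

Let $\bR^{n,2}$ be $\bR^{n+2}$ with the form $\ip XX=X_1^2+\dots+X_n^2-X_{n+1}^2-X_{n+2}^2$. The map
\[
X(x,t)=\rho^{-1}(x_1,\dots,x_n,\cos t,\sin t)
\]
is an isometric covering of $\{\ip XX=-1\}$. We use the same letter for a point and its image. For two points $X=(x,t)$ and $\tilde X=(\tilde x,\tilde t)$,
\begin{equation}\label{product}
-\ip X{\tilde X}=1+\frac{\cos(t-\tilde t)-\cos\dist(x,\tilde x)}{\rho\tilde\rho}.
\end{equation}
A point of $\Lambda$ is represented by the null vector $q_\theta=(\theta,\cos\varphi(\theta),\sin\varphi(\theta))$, and
\begin{equation}\label{productq}
-\rho\ip X{q_\theta}=\cos(t-\varphi(\theta))-\cos\dist(x,\theta).
\end{equation}
Isometries of $\AdS$ extend to the boundary at infinity and preserve the class of entire spacelike hypersurfaces \cite{BSch,Tre}.

Let $g$, $\nabla$, $\nu$ and $h$ be the induced metric, the connection, the future unit normal and the second fundamental form of $\Sigma$. In an orthonormal frame $e_1,\dots,e_n$,
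\begin{equation}\label{gauss}
\nabla_{ij}X=h_{ij}\nu+g_{ij}X,\qquad \nabla_i\nu=\sum_jh_{ij}e_j,\qquad \nabla_lh_{ij}=\nabla_jh_{il}.
\end{equation}
For a fixed $p\in\bR^{n,2}$, the functions $\psi=-\ip Xp$ and $w=\ip\nu p$ therefore satisfy, in a principal frame,
\begin{equation}\label{linear}
\nabla^2\psi=\psi g-wh,\qquad |\nabla\psi|^2=\psi^2+w^2+\ip pp,\qquad w_i=-\kappa_i\psi_i .
\end{equation}
In particular, $\nabla^2\psi=ah+bg$ at a point where $p=a\nu+bX$.

\subsection{Properties of the $\sigma_k$ operator}

We regard $\sigma_k$ and $f=H_k^{1/k}$ also as functions of symmetric matrices. We write $F^{ij}=\partial f/\partial A_{ij}$ and $\cF=\sum_iF^{ii}$, and we denote by $(\kappa|i)$ the vector $\kappa$ with its $i$-th entry deleted. The following facts are standard; see \cite{CNS}.

The cone $\Gamma_k$ is a connected component of $\{\sigma_k>0\}$. A matrix in $\Gamma_k$ has at least $k$ positive eigenvalues, its restriction to any hyperplane lies in $\Gamma_{k-1}$, and it satisfies Maclaurin's inequality $H_{k-1}\geq H_k^{(k-1)/k}$. The function $f$ is concave and homogeneous of degree one, so
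\begin{equation}\label{garding}
\sum_{i,j}F^{ij}(A)B_{ij}\geq f(B)\qquad\text{for }A,B\in\Gamma_k,
\end{equation}
with equality if $B=A$. In particular $\cF\geq1$. At a diagonal matrix, $0<F^{ii}\leq F^{jj}$ if $\kappa_i\geq\kappa_j$, and
\begin{equation}\label{negative}
F^{ii}\geq\cF/n\qquad\text{if }\kappa_i\leq0 .
\end{equation}

\begin{lemma}\label{algebra}
Let $\kappa\in\Gamma_k$, $f(\kappa)=\sigma$ and $\kappa_j\geq1$. Then, with $C=C(n,k,\sigma)$,
\begin{enumerate}
\item[(a)] $\kappa_jF^{jj}\geq1/C$;
\item[(b)] $F^{ii}\leq CF^{jj}$ whenever $\kappa_i\geq\kappa_j/2$;
\item[(c)] $\cF\leq C(\kappa_j+F^{jj})$ if $k=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $F^{jj}=c_0\,\sigma_{k-1}(\kappa|j)$ with $c_0=c_0(n,k,\sigma)>0$.

(a) Recall that $\sigma_k=\kappa_j\sigma_{k-1}(\kappa|j)+\sigma_k(\kappa|j)$. If $\sigma_k(\kappa|j)\leq\sigma_k/2$, we are done. Otherwise $(\kappa|j)\in\Gamma_k$, and Maclaurin's inequality bounds $\sigma_{k-1}(\kappa|j)$ from below.

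(b) We may assume $\kappa_i<\kappa_j$. Put $s_l=\sigma_l(\kappa|ij)$ and $\vartheta=-s_{k-1}/s_{k-2}$, where $s_{k-2}>0$. Then $\kappa_i>\vartheta$ and
\[
\frac{F^{ii}}{F^{jj}}=\frac{\kappa_j-\vartheta}{\kappa_i-\vartheta}.
\]
This is at most $3$ if $\vartheta\leq\kappa_i/2$. Otherwise $\kappa_j<4\vartheta$. From $\sigma_k>0$ and Newton's inequality $s_ks_{k-2}\leq\frac{k-1}ks_{k-1}^2$ we get
\[
(\kappa_i-\vartheta)(\kappa_j-\vartheta)>\vartheta^2-s_k/s_{k-2}\geq\vartheta^2/k,
\]
so the ratio is at most $k(\kappa_j-\vartheta)^2/\vartheta^2\leq9k$.

(c) For $k=2$ we have $\cF=(n-1)(F^{jj}+c_0\kappa_j)$.
\end{proof}

The next lemma is our concavity inequality. It extends \eqref{garding} to matrices stretched in one direction, which need not lie in $\Gamma_k$.

\begin{lemma}\label{concavity}
Let $A,B\in\Gamma_k$, let $\xi$ be a unit vector, and put
\[
J_\tau=I+(\tau-1)\,\xi\otimes\xi,\qquad P(\tau)=\sum_{i,j}F^{ij}(A)(J_\tau BJ_\tau)_{ij}.
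\]
Suppose that $P(0)\leq A_0$ for some $A_0\geq0$. Then $B(\xi,\xi)\geq-nA_0$, and for $|\tau|\geq1$,
\[
P(\tau)\geq f(B)-nA_0(\tau^2-1)\sum_{i,j}F^{ij}(A)\xi_i\xi_j .
\]
\end{lemma}

\begin{proof}
Let $B_0=J_0BJ_0$. Since $B|_{\xi^\perp}\in\Gamma_{k-1}$, we have $\sigma_l(B_0)>0$ for $l<k$. Set
\[
\beta=\max\{0,\ \sigma_k(B_0)/\sigma_{k-1}(B_0)\}.
\]
If $\beta>0$ then $B_0\in\Gamma_k$, and Maclaurin's inequality and \eqref{garding} give $\beta\leq nf(B_0)\leq nP(0)$. Thus $\beta\leq nA_0$ in every case.

Let $B'=J_\tau BJ_\tau+(\tau^2-1)\beta\,\xi\otimes\xi$. Summing principal minors in an orthonormal basis containing $\xi$, we find
\[
\sigma_k(B')=\sigma_k(B_0)+\tau^2\big(\sigma_k(B)-\sigma_k(B_0)\big)+(\tau^2-1)\beta\,\sigma_{k-1}(B_0)\geq\sigma_k(B).
\]
Moreover $\sigma_l(B'+c\,\xi\otimes\xi)=\sigma_l(B')+c\,\sigma_{l-1}(B_0)$. Hence the ray $B'+c\,\xi\otimes\xi$, $c\geq0$, stays in $\{\sigma_k>0\}$ and lies in $\Gamma_k$ for large $c$. It follows that $B'\in\Gamma_k$. Applying \eqref{garding} to $B'$ gives the second assertion. Letting $\tau\to\infty$ in $\sigma_1(B')>0$ gives the first.
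\end{proof}

\subsection{The elliptic equation and its solutions}

The shape operator of the graph of $u$ is
\begin{equation}\label{shape}
A[u]=\frac{\rho\,(I-Du\otimes Du)^{-1}D^2u-(Du\cdot D\rho)\,I}{\sqrt{1-|Du|^2}} .
\end{equation}

\begin{definition}
A \emph{solution with constant $\sigma$} is an entire spacelike hypersurface satisfying \eqref{eq}, or the function $u$ of which it is the graph.
\end{definition}

At a solution, the equation is elliptic and concave in $D^2u$, and it does not involve $u$ itself. Local upper bounds for $(1-|Du|^2)^{-1}$ and for the largest principal curvature $\kappa_{\max}$ make it uniformly elliptic. The Evans--Krylov and Schauder estimates then bound all derivatives. With $L=\sum F^{ij}\nabla_{ij}$, we have $\sum F^{ij}\nabla_lh_{ij}=0$, and \eqref{linear} gives
\begin{equation}\label{Llinear}
L\psi=\psi\cF-\sigma w,\qquad Lw=w\sum_iF^{ii}\kappa_i^2-\sigma\psi .
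\end{equation}

The basic example is
\begin{equation}\label{umbilic}
u=-\arcsin\frac{\sigma\rho}{\sqrt{1+\sigma^2}},
\end{equation}
which has boundary values $0$ and $h=\sigma g$. Its images under isometries preserving the time orientation will be called \emph{umbilic solutions}. Each is the set of points at timelike distance $\operatorname{arccot}\sigma$ to the future of some point.

\begin{lemma}\label{comparison}
Let $u_1$ and $u_2$ be solutions with constants $\sigma'\geq\sigma''$, respectively. Then $u_1-u_2\leq\max_{\bS^{n-1}}(u_1-u_2)$ in $\bS^n_+$. The inequality is strict if $\sigma'>\sigma''$.
\end{lemma}

\begin{proof}
Suppose that $u_1-u_2$ attains its maximum at an interior point. There $Du_1=Du_2$ and $D^2u_1\leq D^2u_2$, so ellipticity forces $\sigma'=\sigma''$ and $D^2u_1=D^2u_2$. Near that point, $u_1-u_2$ therefore solves a linear elliptic equation without zeroth order term. By the strong maximum principle the set of interior maxima is open, so $u_1-u_2$ is constant.
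\end{proof}

Near infinity we shall use Savin's small perturbation theorem \cite[Theorem 1.1]{Sav}.

\begin{lemma}\label{savin}
Let $\mathcal G(M,q,x)$ be a measurable function of a symmetric matrix $M$, a vector $q$ and a point $x\in B_1$, with $\mathcal G(0,0,x)=0$. Assume that it is nondecreasing in $M$ for $|q|\leq\delta$, and that it is $C^2$ and uniformly elliptic for $|M|,|q|\leq\delta$. Then every $C^2$ solution of $\mathcal G(D^2v,Dv,x)=0$ with $|v|\leq c$ in $B_1$ satisfies $\|v\|_{C^{2,1/2}(B_{1/2})}\leq C$. Here $c,C>0$ depend only on $n$, $\delta$, the ellipticity constants and the $C^2$ bound of $\mathcal G$.
\end{lemma}

The lemma applies to the difference between a solution and an umbilic solution with the same constant, because $f$ remains nondecreasing when extended by $0$ outside $\Gamma_k$.

\section{The curvature estimate}\label{sec:curv}

In this section the gradient bound is taken as given.

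\begin{theorem}\label{curvature}
Let $\Sigma$ be the graph of a solution $u$ with constant $\sigma$. Let $p\in\Sigma$, $\psi=-\ip\cdot p$ and $D_R=\{X\in\Sigma:\psi\leq R\}$. Suppose that, for some $R\geq2$ and $\delta>0$, the set $D_{R+1}$ lies over the cap $\{\rho\geq\delta\}$ and $|Du|\leq1-\delta$ on this cap.
\begin{enumerate}
\item[(i)] For every $2\leq k\leq n$,
\[
\max_{D_R}\kappa_{\max}\leq C\Big(1+\max_{\{|\psi-R|\leq1\}}\kappa_{\max}\Big).
\]
\item[(ii)] If $k=2$, then $\kappa_{\max}(p)\leq C$.
\end{enumerate}
The constant $C$ depends only on $n$, $k$, $R$, $\delta$ and positive upper and lower bounds for $\sigma$.
\end{theorem}

\subsection{The difficulties}

Commuting derivatives in $L\log\kappa_{\max}$ produces the negative terms $-\sigma\kappa_{\max}-\cF$. The first comes from the Lorentzian signature and the second from the negative ambient curvature. To absorb the first one needs a weight that depends strongly on the normal, and the gradient of such a weight creates third order terms that concavity does not control. We shall instead let the weight depend on the slope of a chord of $\Sigma$ relative to the tangent plane. The equation is then differentiated only once. The difficulty reappears as the need for a lower bound on $P(\tau)$ in Lemma \ref{concavity} when $|\tau|$ is large, and this is where the reduction to semi-convexity enters.

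\subsection{The test function}

We prove (i) and (ii) together. For distinct $X,Y\in D_{R+1}$ put
\[
d=-1-\ip XY,\qquad r=\sqrt{2d},\qquad z=-\ip{\nu(X)}Y,\qquad s=\frac zr .
\]
By \eqref{product}, $d>0$, and $\psi\geq1$ with equality only at $p$. On $D_{R+1}$ the position vector, the normal and the unit tangent vectors have bounded Euclidean length, so $|w|+|\nabla\psi|\leq C$. The cap is convex, so \eqref{product} also shows that the Euclidean and the intrinsic distance from $X$ to $Y$ are at most $Cr$. Since $z=\ip{\nu}{X-Y}$, there is a controlled constant $K$ with $|s|\leq K$.

Let $N\geq1$ be a constant to be fixed at the end. Constants denoted by $C$ do not depend on $N$, while $C_N$ may. For $X\in D_R$ and $Y\in D_{R+1}\setminus\{X\}$ define
\[
Q(X,Y)=\frac{\hat s\,e^{N\hat s}}r,\qquad
\hat s=\begin{cases}e^{2\psi(X)}s&\text{in case (i)},\\ s-K(\psi(X)-1)&\text{in case (ii)}.\end{cases}
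\]
Let $M=\sup Q$ and $M_0=\limsup_{r\to0}Q$. By Taylor's formula, $M_0=\frac12\max_{D_R}e^{2\psi}\kappa_{\max}$ in case (i). In case (ii), the conditions $Q>0$ and $r\to0$ force $X\to p$, so $M_0=\frac12\kappa_{\max}(p)$. It suffices to bound $M$.

We claim that $M>M_0$. Let $X$ be a point realizing $M_0$. Let $Y$ move along the geodesic through $X$ in the direction of $\kappa_{\max}$, with signed arclength $l$. Then, for some number $c$,
\[
z/r^2=\tfrac12\kappa_{\max}+cl+O(l^2),\qquad e^{N\hat s}\geq1+\tfrac12\kappa_{\max}|l|+O(l^2).
\]
Hence $Q>M_0$ for small $l\neq0$ with $cl\geq0$. Consequently $M$ is attained at a pair $X\neq Y$ with $\hat s>0$. All computations below take place at this pair.

Let $S$ be the inverse of the function $x\mapsto xe^{Nx}$ on $[0,\infty)$. The inequality $Q\leq M$ says that $z\leq W$, with equality at $(X,Y)$, where
\[
W=\begin{cases}e^{-2\psi}\,rS(Mr)&\text{in case (i)},\\ rS(Mr)+Kr(\psi-1)&\text{in case (ii)}.\end{cases}
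\]
We view $W$ as a function of $\psi=\psi(X)$ and of $d$ or $r$. Put $\lambda=W_d=W_r/r$, and let
\[
T=1+N\hat s\quad\text{in case (i)},\qquad T=1+\tfrac12Ns\quad\text{in case (ii)}.
\]
Then $T-1\geq Ns/2$ in both cases, and we claim that
\begin{equation}\label{modulus}
\lambda=(1+\alpha)\frac sr\quad\text{with}\quad0<\alpha\leq\frac1T,\qquad W_{dd}\leq-\Big(1-\frac1T\Big)\frac\lambda{r^2}.
\end{equation}
The last inequality is equivalent to $TrW_{rr}\leq W_r$. The function $\alpha_0=r\partial_r\log S(Mr)=(1+NS)^{-1}$ is decreasing in $r$, so
\[
(rS)_r=(1+\alpha_0)\hat s,\qquad r(rS)_{rr}\leq\alpha_0(1+\alpha_0)\hat s .
\]
This proves \eqref{modulus} in case (i), with $\alpha=\alpha_0=1/T$. In case (ii) we have $\alpha=\alpha_0\hat s/s$. From $T\leq\alpha_0^{-1}+\frac N2(s-\hat s)$ and $N\alpha_0\hat s\leq1$ we get $T\alpha_0\hat s\leq\hat s+\frac12(s-\hat s)$. This gives both $T\alpha\leq1$ and $TrW_{rr}\leq s+\alpha_0\hat s=W_r$.

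Since $\hat s\leq Cs\leq C$ and $Mr=\hat se^{N\hat s}$, we have $r\leq C_N/M$, $\lambda\geq M/C_N$ and $T\leq C_N$. There is nothing to prove if $M\leq C_N$. We may therefore assume that
\begin{equation}\label{small}
Tr\ \text{ and }\ T/\lambda\ \text{ are as small as we wish.}
\end{equation}
In particular $r\leq s$, $z\leq s$ and $Td\leq r\leq1$. Also $Y$ is an interior point of $D_{R+1}$, because $|\psi(X)-\psi(Y)|\leq Cr$.

In case (ii), $\hat s>0$ implies $\psi(X)<2\leq R$. Suppose that $\psi(X)=R$ in case (i). Then $X$ is joined to $Y$ by a geodesic of length at most $Cr$ inside $\{|\psi-R|\leq1\}$. Along it, $-\ip{\nu(X)}{\cdot}$ and its first derivative vanish at $X$. As $|h|\leq C\kappa_{\max}$, formula \eqref{gauss} yields
\[
M\leq C_N\frac z{r^2}\leq C_N\Big(1+\max_{\{|\psi-R|\leq1\}}\kappa_{\max}\Big),
\]
which is the desired estimate. It remains to show that, for a suitable $N$, an interior maximum satisfying \eqref{small} is impossible.

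\subsection{The inequality at the maximum point}

Let $e_1,\dots,e_n$ be a principal frame at $X$. A tilde marks quantities at $Y$. Write $Y=(1+d)X+z\nu+y$ with $y\in T_X\Sigma$. Then
\[
|y|^2=2d+d^2+z^2=r^2(1+d/2+s^2).
\]
We set
\[
e=\frac y{|y|}=\sum_i\xi_ie_i,\qquad\mu_i=\lambda-\kappa_i,\qquad F^{ee}=\sum_iF^{ii}\xi_i^2 .
\]

Differentiating $z-W$ in $X$ gives
\begin{equation}\label{firstX}
|y|\,\mu_i\xi_i=W_\psi\psi_i .
\end{equation}
As $|W_\psi|\leq Cr$, it follows that $|\mu_i\xi_i|\leq C$. By \eqref{small} there is then an index $j$ with $\xi_j^2\geq1/n$ and $|\kappa_j-\lambda|\leq\lambda/2$. Lemma \ref{algebra} now shows that
\begin{equation}\label{Fee}
\lambda F^{ee}\geq\frac1C,\qquad F^{ii}\leq CF^{ee}\ \text{ if }\kappa_i>\lambda,\qquad\cF\leq C(\lambda+F^{ee})\ \text{ if }k=2 .
\end{equation}

Differentiating in $Y$ shows that $\nu-\lambda X$ is orthogonal to $T_Y\Sigma$. Thus
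\[
\nu-\lambda X=a\tilde\nu+bY,\qquad b=z-\lambda(1+d),\qquad a^2+b^2=1+\lambda^2 .
\]
By \eqref{modulus}, $2\lambda d=(1+\alpha)z$ and $\lambda z=(1+\alpha)s^2$. Hence
\[
b=-\lambda+\tfrac12(1-\alpha)z,\qquad a^2=1+(1-\alpha^2)s^2-\tfrac14(1-\alpha)^2r^2s^2 .
\]
To find the sign of $a$, consider the function $\mathcal D=\ip XY\ip\nu{\tilde\nu}-\ip X{\tilde\nu}\ip\nu Y$ on $\Sigma\times\Sigma$. It never vanishes, because the orthogonal complement of a negative definite plane in $\bR^{n,2}$ is positive definite. It equals $1$ on the diagonal, so it is positive. At our pair $a\mathcal D=1+d+\lambda z$, so $a>0$. Therefore
\begin{equation}\label{a}
a\geq1,\qquad a^2\leq1+s^2\leq|y|^2/r^2 .
\end{equation}

The subspace $e^\perp\subset T_X\Sigma$ is orthogonal to $Y$ and to $\nu-\lambda X$, so it lies in $T_Y\Sigma$. One checks directly that its orthogonal complement in $T_Y\Sigma$ is spanned by the unit vector
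\[
\tilde e=a^{-1}\big[(1+d+\lambda z)\,e+|y|(X+\lambda\nu)\big].
\]
For $\tau\in\bR$ put
\[
v_i=e_i+\xi_i(\tau\tilde e-e)\in T_Y\Sigma,\qquad P(\tau)=\sum_iF^{ii}\,\tilde h(v_i,v_i).
\]
Identify the two tangent spaces by the isometry that fixes $e^\perp$ and sends $e$ to $\tilde e$. Then $P$ is the function of Lemma \ref{concavity}, with $A=h$ and $B=\tilde h$.

Let $X$ and $Y$ move along the geodesics with initial velocities $e_i$ and $v_i$. By \eqref{gauss}, we have $d'=|y|(\tau/a-1)\xi_i$ and
\begin{align*}
z''-\lambda d''={}&-\nabla_yh_{ii}+z\kappa_i^2+(1+d-\lambda z)\kappa_i-\lambda(1+d)\\
&+2\mu_i\ip{e_i}{v_i}+a\tilde h(v_i,v_i)+b|v_i|^2,
\end{align*}
where
\[
\ip{e_i}{v_i}=1+\Big(\frac\tau a(1+d+\lambda z)-1\Big)\xi_i^2,\qquad|v_i|^2=1+(\tau^2-1)\xi_i^2 .
\]
At the maximum,
\[
z''-\lambda d''\leq W_{dd}(d')^2+2W_{d\psi}d'\psi_i+W_{\psi\psi}\psi_i^2+W_\psi\psi_{ii}.
\]
We multiply by $F^{ii}$ and sum. The third order term vanishes. Using \eqref{Llinear}, \eqref{firstX} and the identity $2\lambda-\lambda(1+d)+b=-\alpha z$, we arrive at
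\begin{equation}\label{main}
aP(\tau)+\cR(\tau)\leq\sigma(1-d+\lambda z-W_\psi w)\leq\sigma+Cs\qquad\text{for all }\tau\in\bR .
\end{equation}
Here
\begin{align*}
\cR(\tau)={}&G(\tau)F^{ee}+2E(\tau)\sum_iF^{ii}\mu_i\xi_i^2-W_{\psi\psi}\sum_iF^{ii}\psi_i^2\\
&+z\sum_iF^{ii}\kappa_i^2-(\alpha z+\psi W_\psi)\cF,
\end{align*}
and, with $\gamma=|y|^2W_{d\psi}/W_\psi$,
\[
G(\tau)=b(\tau^2-1)-W_{dd}|y|^2\Big(\frac\tau a-1\Big)^2,\qquad E(\tau)=\gamma-1+\frac\tau a(1+d+\lambda z-\gamma).
\]
We shall use \eqref{main} for $\tau=0$ and for $\tau=-T$. By \eqref{modulus} and \eqref{a},
\begin{equation}\label{G}
G(0)\geq\lambda-\frac z2,\qquad G(-T)\geq\lambda\Big[1-T^2+\Big(1-\frac1T\Big)(T+1)^2\Big]\geq(T-1)\lambda .
\end{equation}

\begin{lemma}\label{remainder}
We have $\cR(0)\geq-C$ and $\cR(-T)\geq(T-1-Cs)\lambda F^{ee}$.
\end{lemma}

\begin{proof}
Let $\tau\in\{0,-T\}$.

\emph{Case} (i). Here $W_\psi=-2z$, $W_{\psi\psi}=4z$ and
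\[
\gamma=\lambda|y|^2/z=(1+\alpha)(1+d/2+s^2).
\]
By \eqref{firstX},
\begin{equation}\label{caseone}
|\mu_i\xi_i|\leq Cs,\qquad\gamma\mu_i^2\xi_i^2/\lambda=W_{\psi\psi}\psi_i^2\leq Cz .
\end{equation}
Since $2\psi-\alpha\geq1$, we obtain
\[
\cR(\tau)\geq\sum_iF^{ii}\big[z(1+\kappa_i^2)+\Pi(\mu_i)\xi_i^2\big],\qquad\Pi(\mu):=G(\tau)+2E(\tau)\mu-\frac\gamma\lambda\mu^2 .
\]
As $\alpha=1/T$, we have $E(0)=\gamma-1$ and $E(-T)=\gamma-1+a^{-1}\big(1-\frac12(T-1)d\big)$. Thus $0\leq E(\tau)\leq C$.

Put $m_0=\lambda/(2T)$ and $m_{-T}=(T-1)\lambda$. We claim that $\Pi(0)\geq m_\tau$ and $\Pi(\lambda)\geq m_\tau$. The first inequality follows from \eqref{G} and \eqref{small}. For the second, note that $\Pi(\lambda)=G+(2E-\gamma)\lambda$. If $\tau=0$, this is at least
\[
(\gamma-1)\lambda-z/2\geq\lambda/T-z/2\geq m_0 .
\]
If $\tau=-T$, then $\gamma\geq a^2$ gives
\[
2E-\gamma\geq a^2+\frac2a-2-Td\geq1-Td\geq0 ,
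\]
and the claim follows. We now distinguish three kinds of indices.
\begin{itemize}
\item If $0\leq\kappa_i\leq\lambda$, then $\Pi(\mu_i)\geq m_\tau$, because $\Pi$ is concave.
\item If $\kappa_i<0$, then $\mu_i>\lambda$ and $\mu_i^2-\lambda^2\leq2|\kappa_i|\mu_i^2/\lambda$. By \eqref{caseone},
\[
\Pi(\mu_i)\xi_i^2\geq\Pi(\lambda)\xi_i^2-Cz|\kappa_i|/\lambda\geq m_\tau\xi_i^2-z(1+\kappa_i^2).
\]
\item If $\kappa_i>\lambda$, then $\Pi(\mu_i)\xi_i^2\geq m_\tau\xi_i^2-Cs$ by \eqref{caseone}, and $F^{ii}\leq CF^{ee}$ by \eqref{Fee}.
\end{itemize}
Altogether $\cR(\tau)\geq(m_\tau-Cs)F^{ee}$. In view of \eqref{small}, both assertions follow.

\emph{Case} (ii). Here $W_\psi=Kr$, $W_{\psi\psi}=0$ and $\gamma=1+d/2+s^2$, so
\[
E(\tau)=\frac d2+s^2+\frac\tau a\Big(\frac d2+\alpha s^2\Big).
\]
Since $T\alpha\leq1$ and $Td\leq s$, we have $|E(\tau)|\leq Cs$. Using $|\mu_i\xi_i|\leq C$ and $s/\lambda\leq r$, we get
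\[
2|E(\tau)\mu_i|\xi_i^2\leq Cs|\xi_i|\leq\frac{s\lambda}{4K}\xi_i^2+Cr .
\]
The last inequality in \eqref{Fee}, together with $r\lambda\leq2s$, now gives
\[
\cR(\tau)\geq\Big(G(\tau)-\frac{s\lambda}{4K}\Big)F^{ee}-Cr\cF\geq\Big(G(\tau)-\frac{s\lambda}{4K}-Cr\Big)F^{ee}-Cs .
\]
For $\tau=0$ the last bracket is positive, by \eqref{G} and $s\leq K$. For $\tau=-T$ we conclude from \eqref{G}, $r\leq s\lambda$ and $1\leq C\lambda F^{ee}$.
\end{proof}

\subsection{The curvature lower bound}

The first use of \eqref{main} gives the semi-convexity that we need.

\begin{lemma}\label{lower}
At the maximum point, $\tilde h(\tilde e,\tilde e)\geq-C$ and
\[
aP(-T)\geq\sigma-C(T^2-1)F^{ee}.
\]
\end{lemma}

\begin{proof}
Take $\tau=0$ in \eqref{main}. Lemma \ref{remainder} and $a\geq1$ give $P(0)\leq C$. Both statements now follow from Lemma \ref{concavity}, since $f(\tilde h)=\sigma$ and $1\leq a\leq C$.
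\end{proof}

\subsection{The proof concluded}

We use \eqref{main} a second time, with $\tau=-T$. Lemmas \ref{remainder} and \ref{lower} give
\[
(T-1-Cs)\lambda F^{ee}\leq Cs+C(T^2-1)F^{ee}.
\]
On the right-hand side, $s\leq Cs\lambda F^{ee}$ by \eqref{Fee}, and $C(T+1)\leq\lambda/2$ by \eqref{small}. Dividing by $\lambda F^{ee}$, we find
\[
\tfrac12Ns\leq T-1\leq Cs .
\]
Since $s>0$ and $C$ does not depend on $N$, this is a contradiction once $N$ is fixed large enough. Theorem \ref{curvature} is proved. \qed

\section{The gradient estimate}\label{sec:grad}

Throughout this section, $u_j$ is a sequence of solutions with constants $\sigma^{(j)}\to\sigma>0$, graphs $\Sigma_j$ and boundary values $\varphi_j$. We assume that $u_j$ converges uniformly to a function $u$. The boundary values of $u$ are denoted by $\varphi$, and their graph by $\Lambda$.

\subsection{The estimate inside the domain of dependence}

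The following argument adapts those of Bartnik \cite{Bar} and Bayard \cite{Bay06}.

\begin{lemma}\label{gradient}
If $(x_0,u(x_0))\in\Omega(\Lambda)$, then there is $\delta>0$ such that $|Du_j|\leq1-\delta$ in a fixed neighborhood of $x_0$ for all large $j$.
\end{lemma}

\begin{proof}
Let $p=(x_0,u(x_0)-\epsilon)$, and let $\psi$ and $w$ be as in \eqref{linear}. The function $\cos(u-u(x_0))-\cos\dist(\cdot,x_0)$ is nonnegative on the closed hemisphere and positive on the equator. By \eqref{product} we can therefore fix $\epsilon>0$ so small that, for large $j$, the set $\Sigma_j\cap\{\psi\leq1\}$ is compact and $\psi\geq0$ on it. Put $\eta=1-\psi$. We claim that $w\eta^{2n}\leq\sqrt n$ on this set.

Consider a positive maximum of $w\eta^{2n}$ at which $w>1$. By \eqref{linear}, $0<|\nabla\psi|^2\leq w^2$ there. The first order condition says that $\nabla\psi$ is a principal direction, say $e_n$, with $\kappa_n=-2nw/\eta$. By \eqref{Llinear},
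\begin{align*}
0\geq L\log(w\eta^{2n})&=\sum_iF^{ii}\kappa_i^2-F^{nn}\psi_n^2\Big(\frac{\kappa_n^2}{w^2}+\frac{2n}{\eta^2}\Big)-\frac{2n\psi}\eta\cF+\sigma^{(j)}\Big(\frac{2nw}\eta-\frac\psi w\Big)\\
&\geq\sum_{i<n}F^{ii}\kappa_i^2-2nF^{nn}\frac{w^2}{\eta^2}-\frac{2n}\eta\cF .
\end{align*}
We have $\sum_{i<n}F^{ii}\kappa_i\geq F^{nn}|\kappa_n|$, so the Cauchy--Schwarz inequality and \eqref{negative} give
\[
\sum_{i<n}F^{ii}\kappa_i^2\geq\frac{(F^{nn}\kappa_n)^2}{\cF}\geq4nF^{nn}\frac{w^2}{\eta^2}.
\]
Hence $F^{nn}w^2\leq\eta\cF\leq nF^{nn}$, which proves the claim.

Near $(x_0,u(x_0))$ the function $\eta$ is positive, and $p-\psi X$ is a past directed timelike vector field on $\AdS$. An upper bound for $w=\ip\nu{p-\psi X}$ therefore confines the normals of $\Sigma_j$ to a compact set.
\end{proof}

It remains to keep the limit away from the boundary of $\Omega(\Lambda)$.

\subsection{Boundaries of class $C^1$}

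\begin{lemma}\label{infinity}
Suppose that $\varphi_j\to\varphi$ in $C^1$ and $|D\varphi|<1$. If $\rho(x^{(j)})\to0$, then $\limsup|Du_j(x^{(j)})|<1$, and the principal curvatures of $\Sigma_j$ over $x^{(j)}$ tend to $\sigma$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. Let $\theta_0=(0,\dots,0,1)\in\bS^{n-1}$. After rotations and time translations, we may assume that the first $n-1$ coordinates of $x^{(j)}$ vanish, that $x^{(j)}\to\theta_0$, and that $\varphi_j(\theta_0)=0$. On $\{x_n+\cos t>0,\ |t|<\pi\}$ we use the Poincar\'e coordinates
\[
(\zeta,y,t')=\frac{(x_1,\dots,x_{n-1},\ \rho,\ \sin t)}{x_n+\cos t},\qquad ds^2=\frac{|d\zeta|^2+dy^2-dt'^2}{y^2}.
\]
They are smooth up to $\{y=0\}$, and dilations extend to isometries of $\AdS$. Since $|u_j(x^{(j)})|\leq\dist(x^{(j)},\theta_0)$, the point $X^{(j)}\in\Sigma_j$ over $x^{(j)}$ has coordinates $(0,y_j,t_j')$ with $|t_j'|\leq y_j\to0$.

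Dilate by $1/y_j$. We obtain solutions $\hat u_j$, which converge uniformly along a subsequence, and the images of the points $X^{(j)}$ stay in a compact subset of $\AdS$. By the $C^1$ convergence of $\varphi_j$, the limit of the boundaries contains the hyperplane $\{y=0,\ t'=b\cdot\zeta\}$, where $b=D\varphi(\theta_0)$. The closure of this hyperplane is the graph of $\arcsin(b\cdot(\theta_1,\dots,\theta_{n-1}))$ over all of $\bS^{n-1}$, so it is the whole limit. As $|b|<1$, this graph is the image of $\bS^{n-1}\times\{0\}$ under an isometry. It therefore bounds umbilic solutions $U_j$ with constants $\sigma^{(j)}$.

By Lemma \ref{comparison}, $\hat u_j-U_j\to0$ uniformly. By Lemma \ref{savin} and interpolation, the convergence holds locally in $C^2$. This gives the assertion on the curvatures, and it bounds the dilated normals. The dilations carry the unit vectors $\rho\partial_t$ at $X^{(j)}$ to vectors converging to $\partial_{t'}$. Hence $(1-|Du_j|^2)^{-1/2}=-\ip\nu{\rho\partial_t}$ is bounded at $x^{(j)}$.
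\end{proof}

Applying the lemma to subsequences, we find $\rho_0>0$ such that, for large $j$,
\begin{equation}\label{collar}
|Du_j|\leq1-\rho_0\quad\text{and}\quad\kappa_{\max}\leq2\sigma\qquad\text{on }\{\rho\leq\rho_0\}.
\end{equation}
Integrating along the arc from $x$ to $\theta$ and passing to the limit gives $|u(x)-\varphi(\theta)|<\dist(x,\theta)$. Thus, under the hypotheses of Lemma \ref{infinity}, the graph of $u$ lies in $\Omega(\Lambda)$.

\subsection{Acausal boundaries}

\begin{lemma}\label{horizon}
If $k=2$ and $\Lambda$ is acausal, then the graph of $u$ lies in $\Omega(\Lambda)$.
\end{lemma}

\begin{proof}
Suppose not. Since $u$ is $1$-Lipschitz, \eqref{productq} gives a point $X_0$ of its graph and a vector $q=q_\theta$ with $\ip{X_0}q=0$. Choose $v\in\bR^{n,2}$ with $\ip v{X_0}=2$ and $\ip vq=-1$. Acausality means that $\ip q{q_{\theta'}}<0$ for $\theta'\neq\theta$. After adding a large multiple of $q$ to $v$, we may thus assume that $\ip v{q_{\theta'}}<0$ for all $\theta'$.

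Let $\psi=-\ip\cdot v$. The function $\rho\psi$ extends continuously to infinity and is positive on $\Lambda$. So for large $j$ the sets $\Sigma_j\cap\{\psi\leq0\}$ lie in a fixed compact set, and $\psi\geq-B/2$ on $\Sigma_j$ for a fixed $B>0$.

Let $q_j=(\theta,\cos\varphi_j(\theta),\sin\varphi_j(\theta))$ and $\ell=-\ip\cdot{q_j}$. By \eqref{productq}, $\ell>0$ on $\Sigma_j$. Fix a small $\epsilon\in(0,\frac12)$ and consider
\[
\Phi=\psi+B\ell^\epsilon\qquad\text{on }\Sigma_j .
\]
At points converging to $X_0$ we have $\Phi\to-2$. For large $j$, the function $\Phi$ therefore attains a minimum not exceeding $-1$, and we work at a minimum point. There $\ell^\epsilon\leq1/2$. If $\epsilon$ is small, the number $\beta=\epsilon B\ell^{\epsilon-1}$ satisfies
\[
\beta\geq\epsilon B\,2^{(1-\epsilon)/\epsilon}\geq1,\qquad\beta\ell\leq\epsilon B .
\]
The first order condition reads $v+\beta q_j=a\nu+bX$, where
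\[
b=\psi+\beta\ell\leq\Phi\leq-1,\qquad a^2\leq-\ip{v+\beta q_j}{v+\beta q_j}\leq C\beta ,
\]
and $C$ is independent of $\epsilon$ and $j$. The second order condition gives
\[
ah\geq g+\frac\beta{2\ell}\,d\ell\otimes d\ell .
\]
Since $H_1>0$, it follows that $a>0$. Pairing the first order condition with $q_j$, we get $-a\ip\nu{q_j}=-\ip v{q_j}-b\ell\geq1/2$. By \eqref{linear}, $|\nabla\ell|^2\geq1/(4a^2)$. Hence
\[
\sigma_2(h)\geq\frac1{a^2}\cdot\frac\beta{2\ell}\cdot\frac1{4a^2}\geq\frac1{C\beta\ell}\geq\frac1{CB\epsilon}.
\]
For small $\epsilon$ this contradicts the equation.
\end{proof}

\section{Existence and foliations}\label{sec:exist}

The estimates combine into the following compactness statement.

\begin{lemma}\label{compactness}
Let $u_j$ be solutions with constants $\sigma^{(j)}\to\sigma>0$ and boundary values $\varphi_j$. Assume that either
\begin{enumerate}
\item[(a)] $\varphi_j\to\varphi$ in $C^1$ and $|D\varphi|<1$, or
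\item[(b)] $k=2$, $\varphi_j\to\varphi$ uniformly, and the graph of $\varphi$ is acausal.
\end{enumerate}
Then a subsequence converges, uniformly and in $C^\infty_{\mathrm{loc}}$, to a solution with constant $\sigma$ and boundary values $\varphi$.
\end{lemma}

\begin{proof}
The $u_j$ are $1$-Lipschitz, so a subsequence converges uniformly to some $u$. By Section \ref{sec:grad}, the graph of $u$ lies in $\Omega(\Lambda)$, and $|Du_j|$ stays away from $1$ on compact sets. Let $p\in\Sigma_j$ lie over a fixed compact set. By \eqref{product}, for large $j$ the function $\psi=-\ip\cdot p$ satisfies
\[
C^{-1}\leq\rho\psi\leq C\qquad\text{on }\Sigma_j .
\]
For each $R$, the hypotheses of Theorem \ref{curvature} thus hold with $\delta$ independent of $j$ and $p$. In case (b), part (ii) of that theorem bounds $\kappa_{\max}(p)$. In case (a), we choose $R$ so large that $\rho\leq\rho_0$ on $\{\psi\geq R-1\}$, and we use part (i) together with \eqref{collar}. The Evans--Krylov and Schauder estimates finish the proof.
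\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Uniqueness follows from Lemma \ref{comparison}. If $u$ is a solution with spacelike $C^1$ boundary, Lemma \ref{infinity}, applied to a constant sequence, shows that $\sup|Du|<1$ and that the principal curvatures tend to $\sigma$. The induced metric is then equivalent to that of $\bH^n=(\bS^n_+,\rho^{-2}g_{\bS})$, so it is complete.

By Lemma \ref{compactness}(a), it suffices to prove existence for smooth $\varphi$. Let $I$ be the set of $\vartheta\in[0,1]$ for which there is a solution with boundary values $\vartheta\varphi$. It contains $0$ by \eqref{umbilic}, and it is closed by Lemma \ref{compactness}(a). We show that it is open.

Let $u$ be the solution for some element of $I$. By the first paragraph and \eqref{shape}, $\rho|D^2u|$ is bounded and $\kappa$ stays in a compact subset of $\Gamma_k$. The Evans--Krylov and Schauder estimates, rescaled to balls of radius $\rho/2$, show that $\rho^{l-1}|D^lu|$ is bounded for each $l\geq1$. Extend $\varphi$ smoothly to the closed hemisphere. By \eqref{shape}, $A[u]$ is a smooth function of $(x,Du,\rho D^2u)$. Hence
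\[
(\epsilon,v)\longmapsto f\big(A[u+\epsilon\varphi+\rho v]\big)-\sigma
\]
is a $C^1$ map from a neighborhood of the origin in $\bR\times C^{2,1/2}(\bH^n)$ to $C^{0,1/2}(\bH^n)$. These are the spaces of functions with uniformly bounded H\"older norms on hyperbolic unit balls.

A variation of $\Sigma$ with velocity $\chi\nu$ changes $\nu$ at the rate $\nabla\chi-\chi X$. By \eqref{gauss}, it changes the shape operator at the rate $\nabla^2\chi-\chi(I+h^2)$. Tangential variations do not contribute, since $f(\kappa)$ is constant. The derivative of our map with respect to $v$ at the origin is therefore
\[
v\longmapsto\mathcal J\Big(\frac v{\sqrt{1-|Du|^2}}\Big),\qquad\mathcal J=L-\sum_iF^{ii}(1+\kappa_i^2).
\]
The operator $\mathcal J$ is uniformly elliptic on $\bH^n$, its coefficients are bounded together with their derivatives, and its zeroth order coefficient is at most $-1$. It is surjective: we solve Dirichlet problems on an exhaustion and pass to the limit by the maximum principle and the Schauder estimates. It is injective: for small $c>0$ the function $\rho^{-c}$ is a positive supersolution tending to infinity, so a bounded element of the kernel is dominated in absolute value by every positive multiple of it.

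The implicit function theorem now gives solutions $u+\epsilon\varphi+\rho v$ for all small $\epsilon$, and they are smooth by elliptic regularity. Thus $I=[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Mollify $\varphi$ by averaging over rotations, and multiply by $1-1/j$. This gives smooth functions $\varphi_j$ with $|D\varphi_j|<1$ that converge uniformly to $\varphi$. Theorem \ref{thmA} and Lemma \ref{compactness}(b) yield a solution, and it is unique by Lemma \ref{comparison}.

If $H_2$ is a positive constant, then $H_1$ never vanishes, because $H_1^2\geq H_2$. So exactly one of $u$ and $-u$ satisfies \eqref{eq}. The last statement follows by applying the first to $\varphi$ and to $-\varphi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\Sigma_\sigma$ be the graph of $u_\sigma$. It lies in $\Omega(\Lambda)$ because $|Du_\sigma|<1$. By Lemma \ref{comparison}, $u_\sigma(x)$ is strictly decreasing in $\sigma$. By Lemma \ref{compactness} and uniqueness, it is continuous in $(x,\sigma)$. The $\Sigma_\sigma$ therefore foliate the open set $\{u_\infty<t<u_0\}$, where $u_\infty$ and $u_0$ are the limits as $\sigma\to\infty$ and $\sigma\to0$.

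The lower boundary of $\Omega(\Lambda)$ is the graph of $u_-=\max_\theta(\varphi(\theta)-\dist(\cdot,\theta))$. Fix $x$, and consider the umbilic solution at distance $\operatorname{arccot}\sigma$ to the future of $(x,u_-(x))$. Its boundary values are $u_-(x)+\dist(x,\cdot)\geq\varphi$, so it lies above $\Sigma_\sigma$. By \eqref{product}, its height over $x$ tends to $u_-(x)$ as $\sigma\to\infty$. Hence $u_\infty=u_-$.

Next, a totally geodesic spacelike hyperplane is the limit as $\sigma\to0$ of the umbilic solutions with the same boundary. If this boundary lies below $\Lambda$, Lemma \ref{comparison} shows that the hyperplane lies below the graph of $u_0$. The foliated set thus contains $\Omega^-(\Lambda)$.

In the quasi-Fuchsian case, uniqueness makes each $\Sigma_\sigma$ invariant under the group. Being a Cauchy hypersurface of $\Omega(\Lambda)$, it descends to a Cauchy hypersurface of the quotient. Conversely, a compact spacelike Cauchy hypersurface lifts to a complete spacelike hypersurface in $\Omega(\Lambda)$. The lift is entire, since its projection to $\bH^n$ does not decrease lengths, and its boundary must be $\Lambda$. Theorem \ref{thmB} now gives the count. Finally, the scalar curvature $-n(n-1)(1+\sigma^2)$ of the leaves increases towards the future.
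\end{proof}

\section{Non-existence for Lipschitz boundaries}\label{sec:example}

The obstruction is a singularity of Pogorelov type along a totally geodesic subspace of dimension $n-k+1$. A failure of regularity for the Gauss--Kronecker curvature in flat spacetimes was found by Bonsante and Fillastre \cite{BF}.

\begin{proof}[Proof of Theorem \ref{thmC}]
Let
\[
\varphi(\theta)=\arcsin\Big(m\sqrt{\theta_1^2+\dots+\theta_{k-1}^2}\Big),
\]
which is $m$-Lipschitz. Write $X=(\xi,\zeta,\tau)\in\bR^{k-1}\times\bR^{n-k+1,1}\times\bR$, where $\tau=X_{n+2}$, and put $\varrho=|\xi|$. Then $\Lambda$ consists of the null directions with $\tau=m\varrho$ and $X_{n+1}>0$. It is invariant under the connected group $SO(k-1)\times SO_0(n-k+1,1)$. Suppose that $\Lambda$ bounds a solution $u$ with constant $\sigma$. By uniqueness, its graph $\Sigma$ is invariant as well.

\emph{Step 1: $\tau<0$ over the pole $o$ of $\bS^n_+$.} Since $\varphi$ vanishes somewhere, $|u(o)|<\pi/2$. The orbit through the point over $o$ has dimension $n-k+1$ and is tangent there to the directions $x_k,\dots,x_n$. Together with the $SO(k-1)$ symmetry, this gives $Du(o)=0$. Hence $\nabla\tau=0$ at that point, and by \eqref{gauss},
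\[
\nabla^2\tau=\cos u(o)\,h+\sin u(o)\,g .
\]
This form vanishes on the tangent space of the orbit, on which $\tau$ is constant. On the other hand, $h$ is positive definite on a subspace of dimension $k$. The two subspaces intersect nontrivially, so $\tau=\sin u(o)<0$.

\emph{Step 2: a negative minimum.} Define $\chi$ on $[0,\infty)$ by
\[
\chi(0)=0,\qquad\chi'(0)=\frac m3,\qquad\chi''(\varrho)=\frac m6\,\varrho^{-1/2}e^{-\varrho}.
\]
Then $m/3\leq\chi'\leq2m/3$. Consider the invariant function $\Phi=\tau-\chi(\varrho)$ on $\Sigma$. The orbits in $\Sigma$ are spacelike, so $\zeta$ is timelike or zero, and every orbit meets the slice $\{x_k=\dots=x_n=0\}$. At infinity in this slice, $\varrho\to\infty$ and $\tau/\varrho\to m$, so $\Phi\to\infty$. By Step 1, $\Phi$ attains a negative minimum. At a minimum point $\xi\neq0$, because $\Sigma$ is smooth and $\chi'(0)>0$.

\emph{Step 3: the curvature at the minimum.} The first order condition reads $(\chi'\xi/\varrho,0,1)=a\nu+bX$, where $a^2+b^2=1-(\chi')^2$ and
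\[
b=\tau-\varrho\chi'<-\Delta,\qquad\Delta:=\varrho\chi'-\chi=\int_0^\varrho l\,\chi''(l)\,dl .
\]
The second order condition gives
\[
ah\geq\Delta\,g+\chi''\,d\varrho^2+\frac{\chi'}\varrho\big(|d\xi|^2-d\varrho^2\big).
\]
Since $H_1>0$, it follows that $0<a\leq1$. The form $|d\xi|^2-d\varrho^2$ is the squared length of the projection onto the tangent space of the $SO(k-1)$-orbit. This space has dimension $k-2$ and is orthogonal to $\nabla\varrho$, and $|\nabla\varrho|\geq1$ by \eqref{linear}. Therefore
\[
\sigma_k(h)\geq\max\big\{\Delta^k,\ (\chi'/\varrho)^{k-2}\chi''\Delta\big\}.
\]
If $\varrho\geq1$, the first entry is at least $cm^k$, with $c=c(k)>0$. If $\varrho\leq1$, the second is at least $cm^k\varrho^{3-k}\geq cm^k$, because $k\geq3$. In either case $\sigma\geq c(n,k)\,m$.
\end{proof}

\end{document}
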